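\documentclass[a4paper,11pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,enumerate}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\spaces}{\mathscr{S}}
\newcommand{\Bsc}{\mathscr{B}\mathrm{sc}}
\newcommand{\Snglr}{\mathscr{S}\mathrm{nglr}}
\newcommand{\Btop}{\Bsc^{\mathrm{top}}}
\newcommand{\Bsm}{\Bsc^{\mathrm{sm}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exit}{Exit}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
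\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Smoothing theory for stratified spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when a $C^0$-stratified space $X\to P$ admits a conically smooth structure, or a Thom--Mather structure, and in how many ways. We attach to $X$ a tangent classifier, which is a functor from $\Exit_P(X)\op$ to an $\infty$-category of topological singularity types. If no stratum has dimension four, we prove that the space of smooth structures on $X$ is equivalent to the space of lifts of this functor to smooth singularity types. Nothing is assumed about the depth, the codimensions or the links. For manifolds this is the classification theorem of Kirby and Siebenmann. A relative version covers spaces with strata of all dimensions: once the four-skeleton is smoothed, extending the smoothing is a lifting problem. We deduce an obstruction theory along the strata, a version of Morlet's theorem for singular discs, and a homotopy-theoretic criterion for a stratified space to be homeomorphic to a Whitney stratified set.
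\end{abstract}

\tableofcontents

\section{Introduction}

A topological $n$-manifold $X$ has a tangent microbundle, classified by a map $X\to B\mathrm{Top}(n)$, and a smooth structure on $X$ lifts this map to $BO(n)$. Kirby and Siebenmann proved that, for $n\neq4$, the space of smooth structures is equivalent to the space of lifts \cite[Essay V]{KS}. Outside dimension four, the difference between topological and smooth manifolds is therefore a matter of homotopy theory.

In this paper we prove the corresponding theorem for stratified spaces. On the topological side we use the \textit{$C^0$-stratified spaces} of \cite{AFT}, which include the topological pseudomanifolds. They are locally of the form $\R^i\times C(Z)$, where $C(Z)$ is the open cone on a compact space of the same kind. On the smooth side there are two standard notions. One is that of a \textit{conically smooth structure} \cite{AFT}. The other is that of a \textit{Thom--Mather structure} \cite{Mather}, the intrinsic form of a Whitney stratification. Our arguments apply to both, and the word \textit{smoothing} refers to either one, fixed once and for all.

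Volpe \cite{Volpe} found an obstruction to smoothing in the exit path $\infty$-category. For a compact $C^0$-stratified space $X\to P$, he proved that $\Exit_P(X)$ is a compact $\infty$-category, and that it is finite if $X$ is conically smooth. An example of Quinn \cite{Quinn82} then gives a space with no conically smooth structure. Finiteness is only a necessary condition, since every closed topological manifold satisfies it. We show that the same $\infty$-category carries a complete obstruction.

\begin{definition}
A \textit{basic} is a stratified space of the form $\R^i\times C(Z)$. We write $\Btop$ for the $\infty$-category of $C^0$ basics and stratified open embeddings, and $\Bsm$ for that of smooth basics and smooth open embeddings.
\end{definition}

Every $C^0$-stratified space has a \textit{tangent classifier} $\tau_X:\Exit_P(X)\op\to\Btop$, which sends a point to a conical neighbourhood of it (Proposition~\ref{classifier}). It also has a space of smoothings $\Sm(X)$, whose simplices are smooth families of smoothings. Our main result compares the two.

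\begin{theorem}[Theorem~\ref{main}]\label{introA}
Let $X\to P$ be a $C^0$-stratified space with no stratum of dimension four. Then $\Sm(X)$ is equivalent to the space of lifts
\[
\begin{tikzcd}
 & \Bsm\arrow[d]\\
\Exit_P(X)\op\arrow[r,"\tau_X"']\arrow[ur,dashed] & \Btop.
\end{tikzcd}
\]
In particular, $X$ admits a smoothing if and only if $\tau_X$ lifts, and isotopy classes of smoothings correspond bijectively to homotopy classes of lifts.
\end{theorem}

The hypothesis concerns only the strata of $X$. The links may have strata of any dimension and with any fundamental group. The hypothesis cannot be dropped, even for manifolds: the tangent microbundle of the $4$-manifold $E_8\#E_8$ lifts to $BO(4)$ \cite[Chapter 8]{FQ}, but this manifold has no smooth structure \cite{Donaldson}.

Our second result shows that every failure of Theorem~\ref{introA} is concentrated on the four-skeleton. Let $Q\subset P$ be downward closed, and let $X_Q$ be the corresponding closed union of strata. A smoothing of $X_Q$ can only extend to $X$ if every point has a conical chart which is smooth on $X_Q$. When this local condition holds we call $X$ \textit{$Q$-smooth}. The tangent classifier then takes values in the $\infty$-category $\Bsc^Q$ of $Q$-smooth basics.

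\begin{theorem}[Theorem~\ref{main}]\label{introB}
Let $X$ be a $Q$-smooth space such that $X_Q$ contains all strata of dimension four. Then the space of smoothings of $X$ extending the given smoothing of $X_Q$ is equivalent to the space of lifts of $\tau_X$ along $\Bsm\to\Bsc^Q$.
\end{theorem}

One may always take $X_Q$ to be the union of the strata of dimension at most four. The smoothing problem for an arbitrary $C^0$-stratified space is thus reduced to one for a space of dimension at most four, together with the local condition above and a lifting problem.

The lifting problem can be solved one stratum at a time. The obstructions along $X_p$ lie in the cohomology of $X_p$, with coefficients in the homotopy groups of a space $F$ attached to the local singularity (Theorem~\ref{obstruction}). We do not compute these groups, which include those of $\mathrm{Top}(n)/O(n)$. We do identify $F$ as a delooping of a diffeomorphism group, extending Morlet's theorem \cite{BL}.

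\begin{theorem}[Theorem~\ref{morlet}]
Let $B=\R^i\times C(Z)$ be a smooth basic with no stratum of dimension four, and let $F$ be the homotopy fiber of $\Sm(B)\to\Sm(B\setminus\R^i)$. The classifying space of the group of compactly supported smooth automorphisms of $B$ is a component of $\Omega^iF$.
\end{theorem}

For Thom--Mather structures, Theorem~\ref{introA} has a consequence which can be stated in classical terms.

\begin{corollary}[Corollary~\ref{whitney}]
A compact $C^0$-stratified space with no stratum of dimension four is stratified homeomorphic to a Whitney stratified subset of some $\R^N$ if and only if its tangent classifier lifts to Thom--Mather basics. In that case it is triangulable, and its exit path $\infty$-category is finite.
\end{corollary}

The closest earlier results are the following. Lashof and Rothenberg \cite{LR} developed smoothing theory for locally linear actions of finite groups, where the singularities are linear. Anderson and Hsiang \cite{AH76,AH80} studied piecewise linear structures on stratified spaces. They reduced the problem of fitting a PL stratum to a PL complement to a reduction of structure group, and related such problems to lower $K$-theory \cite{AH77}. Theorem~\ref{obstruction} is a smooth counterpart of their reduction. Quinn \cite{Quinn82} found the obstruction to the existence of mapping cylinder neighbourhoods. Hughes, Taylor, Weinberger and Williams \cite{HTWW} classified neighbourhoods in spaces with two strata. A tangent classifier for spaces which are already conically smooth was introduced in \cite{AFT}. We know of no earlier classification of smoothings for general stratified spaces.

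The plan of our proof is that of \cite[Essays II and V]{KS}. Engulfing gives a bundle theorem, and the bundle theorem together with isotopy extension shows that smoothings form a flexible sheaf in the sense of Gromov \cite{Gromov}. Two geometric results are needed to carry this out for stratified spaces. The first extends families of homeomorphisms from a closed union of strata, in all dimensions (Proposition~\ref{extend}). The second is a smooth stratified engulfing theorem (Proposition~\ref{engulf}). Neither uses handle decompositions or $h$-cobordisms of links, which is why no condition on the links appears.

\section{Extension of isotopies}

In this section we fix our conventions and prove an isotopy extension theorem for homeomorphisms which are smooth on a closed union of strata. A reader interested only in Theorem~\ref{introA} may take $Q=\emptyset$ throughout, in which case Siebenmann's Theorem~\ref{siebenmann} can replace Proposition~\ref{extend}.

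\subsection{Preliminaries}

We fix a finite poset $P$. A \textit{stratified space} is a second countable, Hausdorff, finite-dimensional $C^0$-stratified space $X\to P$. Thus every $x\in X_p$ has an open neighbourhood, called a \textit{chart centered at $x$}, which is isomorphic to a basic $\R^i\times C(Z)$. Here $Z\to P_{>p}$ is a compact stratified space, and $x$ is the origin of the \textit{core} $\R^i\times\{\ast\}$, which lies over $p$. All maps between stratified spaces commute with the maps to $P$. We may assume that each stratum is equidimensional, by refining $P$ if necessary.

A \textit{smoothing} is either a maximal conically smooth atlas or a Thom--Mather structure. The latter consists of smooth structures on the strata and a system of control data, two systems being identified if they agree near each stratum. In that case ``smooth map'' means controlled map. A \textit{smooth space} is a stratified space with a smoothing. We use only the following properties.

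\begin{enumerate}[(S1)]
\item Smoothings and smooth maps can be restricted to open subsets and glued. A smooth homeomorphism with smooth inverse identifies smoothings. A smoothing induces one on each closed union of strata, and makes each stratum a smooth manifold. If $M$ is smooth and $S$ is a smooth manifold, then $M\times S$ is smooth, and a map into it is smooth when its two components are. If $Z$ is compact and smooth, then $C(Z)$ is smooth and contains $Z\times(0,\infty)$ as a smooth open subspace. Every point of a smooth space is the center of a smooth chart $\R^i\times C(Z)$.
\item Every open cover of a smooth space admits a smooth partition of unity.
\item A smooth space $M$ has a sheaf of \textit{admissible vector fields}, preserved by smooth isomorphisms. They are tangent to the strata, act on smooth functions, and form a module over smooth functions. On $M\times S$, the vector fields of $S$ are admissible. Every admissible field has a smooth maximal flow, defined on an open subset of $M\times\R$.
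\end{enumerate}

For conically smooth spaces, see \cite[Sections 3 and 7.1]{AFT}. The admissible fields are the parallel vector fields of \cite[Definition 8.1.2]{AFT}, and their flows are given by \cite[Lemma 8.1.3]{AFT}. For Thom--Mather spaces, the admissible fields are the controlled vector fields; see \cite[Sections 8--11]{Mather} and \cite[Chapters 1 and 2]{Verona}. Note that by (S3) a trajectory can be continued as long as it stays in a compact set.

\begin{definition}
Let $Q\subset P$ be downward closed. A \textit{$Q$-smooth space} is a stratified space $X$ with a smoothing of $X_Q$, such that every point is the center of a chart $\R^i\times C(Z)$ which is a smooth isomorphism over $Q$, with $Z$ compact and $Q$-smooth. An open embedding is \textit{$Q$-smooth} if over $Q$ it is a smooth isomorphism onto its image. We say that $X$ \textit{avoids dimension four} if $\dim X_p\neq4$ for every nonempty stratum with $p\notin Q$.
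\end{definition}

The recursion ends because $Z$ lies over $P_{>p}$. An $\emptyset$-smooth space is a stratified space, and a $P$-smooth space is a smooth space. Every smooth space is $Q$-smooth. From now on $Q$ is fixed, and a smoothing of a $Q$-smooth space is required to extend the given smoothing over $Q$.

\subsection{Extension from a closed union of strata}

Fix a metric $d$ on a stratified space $X$, and put $I=[-1,1]$. In this subsection an \textit{isotopy} of $X$ is a continuous family $h=(h_t)_{t\in I^k}$ of homeomorphisms with $h_0=\id$, all supported in one compact set. Isotopies are composed pointwise in $t$. An isotopy of an open subset is regarded as an isotopy of $X$. For $A\subset X$ we put
\[
\|h\|_A=\sup\{d(h_tx,x)\mid t\in I^k,\ x\in A\},\qquad \|h\|=\|h\|_X .
\]

We use Siebenmann's deformation theorem and isotopy extension theorem, in their stratum-preserving forms \cite[Sections 2 and 4, Theorem 6.5 and Complement 6.6]{Siebenmann}.

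\begin{theorem}[Siebenmann]\label{siebenmann}
Let $V\subset X$ be open and $C\subset V$ compact.
\begin{enumerate}[(i)]
\item Let $A\subset X$ be closed, with closed neighbourhood $A'$. Consider open embeddings $e:V\to X$ which are the identity on $A'\cap V$. To each such $e$ sufficiently close to the inclusion one can assign continuously a homeomorphism $\hat e$ of $X$, supported in a fixed compact subset of $V$, with $\hat e=e$ on $C$ and $\hat e=\id$ on $A$. The inclusion is assigned the identity.
\item Let $(e_t)_{t\in I^k}$ be a continuous family of open embeddings $V\to X$, with $e_0$ the inclusion. Then there is an isotopy $g$ of $X$ with $g_t=e_t$ on $C$.
\end{enumerate}
\end{theorem}

The next lemma is the fragmentation argument of Edwards and Kirby \cite{EK}, with an estimate added.

\begin{lemma}\label{fragment}
Let $h$ be an isotopy, $\mathscr V$ an open cover of $X$, and $\eps>0$. Then $h=f^m\cdots f^1$, where each $f^j$ is an isotopy of a member of $\mathscr V$, and $\|f^j\cdots f^1\|_A\leq\|h\|_A+\eps$ for all $j$ and all $A\subset X$.
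\end{lemma}

\begin{proof}
Suppose that a compact set $K$ is covered by open sets $V_1$ and $V_2$. Choose a compact neighbourhood $K^+\subset V_1\cup V_2$ of $K$, and a compact set $C\subset V_1$ whose interior contains $K^+\setminus V_2$. Apply Theorem~\ref{siebenmann}(i) with $V=V_1$ and with $A$ the closure of $X\setminus K^+$. A homeomorphism $u$ supported in $K$ and close to the identity factors as $\hat u\circ(\hat u^{-1}u)$. The first factor is supported in $V_1$, and the second in $K^+\setminus\operatorname{int}C\subset V_2$. By induction, such a $u$ is a product of a fixed number of homeomorphisms supported in fixed compact subsets of members of $\mathscr V$. The factors depend continuously on $u$ and are the identity when $u$ is.

Let $K$ be the support of $h$, and apply this to $u^l_t=h_{lt/n}\circ h_{(l-1)t/n}^{-1}$ for $1\leq l\leq n$. If $n$ is large, all partial products of the factors of $u^l$ have norm at most $\eps$. We have $h=u^n\cdots u^1$, and each partial product of the resulting factorization is within $\eps$ of $t\mapsto h_{lt/n}$ for some $l$.
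\end{proof}

\begin{lemma}\label{damp}
Let $A\subset X$ be a closed union of strata, and let $f^1,\dots,f^m$ be isotopies of $A$ with $\|f^j\cdots f^1\|\leq c$ for all $j$. For each $j$, let $K_j\subset A$ be compact of diameter less than $\eps$. Let $\mathscr E_j$ be a set of isotopies of $X$ extending $f^j$, which has a member supported in any given neighbourhood of $K_j$. Then there are $F^j\in\mathscr E_j$ with $\|F^m\cdots F^1\|\leq c+2\eps$.
\end{lemma}

\begin{proof}
Suppose that $F^1,\dots,F^{j-1}$ have been chosen, and put $G^j=F^{j-1}\cdots F^1$. The function $y\mapsto\sup_td(y,(G^j_t)^{-1}y)$ is continuous, and at most $c$ on $A$. It is therefore less than $c+\eps$ on a neighbourhood $N_j$ of $K_j$ of diameter less than $\eps$. Choose $F^j$ supported in $N_j$.

Now follow a point $x$ under $F^1_t,\dots,F^m_t$ in turn. If it moves at all, let $F^j_t$ be the last map which moves it. Then $y=G^j_tx$ lies in $N_j$, so $d(x,y)<c+\eps$. The final position also lies in $N_j$, so it is within $\eps$ of $y$.
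\end{proof}

Extension results of the following kind are known for homotopically stratified spaces under dimension restrictions \cite{Quinn88,HTWW}. For locally conical spaces no restriction is needed.

\begin{proposition}\label{extend}
Let $Y\subset X$ be a closed union of strata. Every isotopy $h$ of $Y$ extends to an isotopy of $X$.
\end{proposition}

\begin{proof}
We argue by induction on the number of strata of $Y$, for all $X$ at once. Whenever the proposition is known for a given number of strata, it holds in the following stronger form.
\begin{itemize}
\item[($\ast$)] The extension can be chosen with support in any given neighbourhood of the support of $h$, and with norm at most $\|h\|+\eps$.
\end{itemize}
For the support, replace $X$ by the neighbourhood. For the norm, apply Lemma~\ref{fragment} to a cover by small sets, and then Lemma~\ref{damp} with $K_j$ the support of $f^j$.

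Suppose that $Y$ is a single stratum. By Lemma~\ref{fragment} we may assume that $h$ is supported in the core of a chart $\R^i\times C(Z)$. Choose a compactly supported continuous function $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=1$. Then $(v,[s,z])\mapsto(h_{\chi(s)t}(v),[s,z])$ is an extension.

In general, let $Y_0$ be a closed stratum of $Y$, and put $\rho=d(-,Y_0)$. The restriction of $h$ to $Y_0$ extends to $X$. Composing with the inverse of this extension, we may assume that $h$ is the identity on $Y_0$. All isotopies below will be supported in one relatively compact open neighbourhood of the support of $h$.

We claim that, for every $\eps>0$, there is an isotopy $a$ of $Y$ which agrees with $h$ near $Y_0$, is supported in $\{\rho<\eps\}$, and has norm at most $3\eps$. Apply Lemma~\ref{fragment} to a cover of $Y$ by charts of diameter less than $\eps$. The partial products of the factors $f^j$ have norm at most $\eps$ on $Y_0$. If the chart supporting $f^j$ misses $Y_0$, let $\mathscr E_j=\{\id\}$. Otherwise the chart meets $Y_0$ exactly in its core. In this case let $\mathscr E_j$ consist of the conjugates of $f^j$ by radial homeomorphisms of the cone which are the identity near the cone point. These agree with $f^j$ near $Y_0$, and their supports can be squeezed into any neighbourhood of a fixed compact subset of the core. Lemma~\ref{damp}, applied to $Y_0\subset Y$, proves the claim.

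Let $a$ be as in the claim, and choose $0<r<\eps/2$ such that $a=h$ on $\{\rho\leq2r\}$. Let $a'$ be given by the claim for $r/2$ in place of $\eps$. Then $a(a')^{-1}$ has norm at most $6\eps$, is compactly supported in $\{0<\rho<\eps\}$, and agrees with $h$ near $\{\rho=r\}$.

Repeating this with smaller and smaller $\eps$, we obtain numbers $c_1>r_1>c_2>r_2>\cdots$ tending to $0$, and isotopies $g^n$ of $Y$ with $\|g^n\|\to0$. Here $g^n$ is supported in the band $\{c_{n+1}<\rho<c_n\}$ and agrees with $h$ near $\{\rho=r_n\}$. An infinite product of isotopies with disjoint supports and with norms tending to $0$ converges uniformly, as does its inverse. Hence $g=\prod_ng^n$ is an isotopy of $Y$.

The isotopy $g^{-1}h$ is the identity near each level $\{\rho=r_n\}$. Since $I^k$ is connected, it preserves the bands $\{r_{n+1}<\rho<r_n\}$ and $\{\rho>r_1\}$. It is therefore a product of isotopies of these bands. Their norms tend to $0$, because $g^{-1}h$ is the identity on $Y_0$.

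Thus each of $g$ and $g^{-1}h$ is a product of isotopies supported in disjoint bands, with norms tending to $0$. The bands miss $Y_0$. By induction and ($\ast$), the factors extend to the corresponding bands of $X$, with norms still tending to $0$. The products of these extensions extend $g$ and $g^{-1}h$.
\end{proof}

\subsection{Isotopy extension for $Q$-smooth spaces}

\begin{proposition}\label{isotopyextension}
Let $X$ be $Q$-smooth, $V\subset X$ open and $C\subset V$ compact. Let $h:V\times\R^k\to X\times\R^k$ be a $Q$-smooth open embedding over $\R^k$, with $h_0$ the inclusion. Then there is a $Q$-smooth automorphism $g$ of $X\times\R^k$ over $\R^k$ which agrees with $h$ on $C\times\R^k$.
\end{proposition}

\begin{proof}
Put $Y=X_Q$, and choose a compact neighbourhood $C'\subset V$ of $C$. We first work on $Y$. Let $\phi$ be a compactly supported smooth function on $V\cap Y$ which equals $1$ near $C'\cap Y$. The admissible fields
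\[
\xi_j=\partial_{t_j}+(\phi\circ h^{-1})\,(h_\ast\partial_{t_j}-\partial_{t_j}),\qquad 1\leq j\leq k,
\]
on $Y\times\R^k$ lift $\partial_{t_j}$, and equal $\partial_{t_j}$ outside a set which is proper over $\R^k$. So they are complete. Let $b(y,t)$ be obtained from $(y,0)$ by following $\xi_1,\dots,\xi_k$ in turn for times $t_1,\dots,t_k$. Then $b$ is a smooth automorphism of $Y\times\R^k$ over $\R^k$. It agrees with $h$ on $C'\cap Y$, and has compact support over each cube $[-n,n]^k$.

Over such a cube, Theorem~\ref{siebenmann}(ii) gives an isotopy $G$ of $X$ with $G=h$ on $C'$. Then $(G|_Y)^{-1}b$ is an isotopy of $Y\setminus C$. By Proposition~\ref{extend} it extends to an isotopy $H$ of $X\setminus C$. The isotopy $g^n=GH$ equals $b$ on $Y$ and $h$ on $C$.

Let $\pi:[-n-1,n+1]^k\to[-n,n]^k$ be a retraction. Replacing $g^{n+1}_t$ by $g^{n+1}_t\,(g^{n+1}_{\pi(t)})^{-1}\,g^n_{\pi(t)}$ preserves these two properties and makes $g^{n+1}$ extend $g^n$. Doing this for each $n$ in turn, we let $g$ be the union of the $g^n$.
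\end{proof}

\section{The bundle theorem}

We now show that a smooth family of smoothings of a fixed stratified space is smoothly trivial. For compact spaces this follows at once by integrating vector fields. For noncompact spaces the trajectories may escape to infinity, and we use engulfing to prevent this.

\subsection{Engulfing}

A \textit{smooth isotopy} of a smooth space $M$ is a smooth automorphism $(g_s)_{s\in\R}$ of $M\times\R$ over $\R$ with $g_0=\id$, such that all $g_s$ are supported in one compact set. We call $g_1$ its \textit{end}. The following lemma is the only place where dimension four is excluded.

\begin{lemma}\label{approx}
For $n\neq4$, every compactly supported homeomorphism $f$ of the open unit ball in $\R^n$ is a uniform limit of ends of smooth isotopies of the ball.
\end{lemma}

\begin{proof}
The homeomorphism $f$ is a uniform limit of compactly supported diffeomorphisms. For $n\leq3$ this is due to Munkres \cite{Munkres}. For $n\geq5$ it follows from the Alexander trick and the theorem of Munkres, Connell and Bing, in the form of \cite[Lemma 2]{Mueller}. Let $g$ be such a diffeomorphism, and let $\lambda_s$ be multiplication by $s$. As $s$ decreases from $1$ to $\eps$, the maps $g\circ\lambda_sg^{-1}\lambda_s^{-1}$ form a smooth isotopy starting at the identity. Its end tends uniformly to $g$ as $\eps\to0$.
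\end{proof}

\begin{lemma}\label{smoothextend}
Let $M$ be a smooth space. Every smooth isotopy of a stratum $M_p$ extends to a smooth isotopy of $M$ which is the identity on $M_q$ unless $q\geq p$.
\end{lemma}

\begin{proof}
In a smooth chart $\R^i\times C(Z)$ centered on $M_p$, the time-dependent velocity field of the isotopy extends by the product structure to an admissible field. Patch finitely many of these extensions with compactly supported smooth functions whose sum is $1$ on the support of the isotopy, and integrate. The charts used meet only strata $M_q$ with $q\geq p$.
\end{proof}

\begin{proposition}\label{engulf}
Let $N$ be a compact space with a continuous map to $P$, and let $M$ be a smooth space with underlying stratified space $N\times\R$. Suppose that every stratum $M_p$ of dimension four is the product $N_p\times\R$ of smooth manifolds. Then for all $a<b$ there is a smooth isotopy of $M$ whose end maps $N\times(-\infty,b]$ into $N\times(-\infty,a)$.
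\end{proposition}

\begin{proof}
List the elements of $P$ as $p_1,p_2,\dots$ in an order refining the partial order. Then $Y_l=N_{p_1}\cup\dots\cup N_{p_l}$ is closed in $N$. We show by induction on $l$ that the end $g$ of some smooth isotopy maps $Y_l\times(-\infty,b]$ into $N\times(-\infty,a)$. For $l=0$ take $g=\id$.

Given $g$ for $Y_l$, put $U=g^{-1}(N\times(-\infty,a))$ and $S=N_{p_{l+1}}$. Since $g$ has compact support, $U$ contains $N\times(-\infty,a_0]$ for some $a_0<a$. By compactness, $U$ also contains $O\times(-\infty,b]$ for some open $O\supset Y_l$. The set $C=S\setminus O=Y_{l+1}\setminus O$ is compact.

Call a compactly supported homeomorphism of $S\times\R$ a \textit{push} if it has the form $(z,s)\mapsto(z,\mu_z(s))$ with $\mu_z(s)\leq s$. For $z\in C$, cover $\{z\}\times[a_0-1,b]$ by finitely many relatively compact coordinate balls of the smooth manifold $M_{p_{l+1}}$. A finite composite of pushes supported in these balls takes $(z,b)$ below the level $a_0$, and it does the same for all points near $z$. A composite of pushes moves each point at least as far down as any one of its factors does. Since $C$ is compact, we obtain a finite composite $f$ of pushes, each supported in a coordinate ball, which takes $C\times\{b\}$ below the level $a_0$. Then
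\[
f(S\times(-\infty,b])\subset\bigl(O\times(-\infty,b]\bigr)\cup\bigl(N\times(-\infty,a_0]\bigr)\subset U .
\]

If $\dim M_{p_{l+1}}\neq4$, approximate each factor of $f$ using Lemma~\ref{approx}. This gives the end $f'$ of a smooth isotopy of $M_{p_{l+1}}$, as close to $f$ as we wish, such that $f$ and $f'$ are supported in a fixed compact set $L$. The image under $f$ of $L\cap(S\times(-\infty,b])$ is a compact subset of $U$. Hence $f'(S\times(-\infty,b])\subset U$ if the approximation is close enough. If $\dim M_{p_{l+1}}=4$, the product structure is smooth. We then obtain $f'$ directly, as the time-one map of $-\chi\partial_s$ for a suitable compactly supported smooth function $\chi\geq0$.

By Lemma~\ref{smoothextend}, $f'$ extends to the end of a smooth isotopy of $M$ which is the identity on $Y_l\times\R$. The composite $gf'$ has the required property for $Y_{l+1}$.
\end{proof}

\subsection{Families of smoothings}

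\begin{definition}
Let $X$ be $Q$-smooth and $S$ a smooth manifold. A \textit{family of smoothings} of $X$ over $S$ is a smoothing of $X\times S$ which is the product smoothing on $X_Q\times S$, and which is locally isomorphic over $S$ to products $M\times S'$, with $M$ smooth and $S'\subset S$ open.
\end{definition}

Families can be pulled back along smooth maps to $S$, and along $Q$-smooth open embeddings over $S$. By (S2) and (S3), every vector field on $S$ lifts to an admissible field on the total space of a family.

\begin{theorem}\label{bundle}
Let $X$ be a $Q$-smooth space which avoids dimension four. Let $\Sigma$ be a family of smoothings of $X$ over $\R^k$, with fiber $\sigma$ over $0$. Then there is a smooth isomorphism $\psi:(X,\sigma)\times\R^k\to(X\times\R^k,\Sigma)$ over $\R^k$ with $\psi_0=\id$.
\end{theorem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Put $E=(X\times\R^k,\Sigma)$, and write points of $\R^k$ as $(q,t)\in\R^{k-1}\times\R$. Fix $T>0$ and put $J=[-T,T]^{k-1}$. We first trivialize $E$ over $(-T,T)^k$, by constructing a lift of $\partial_t$ whose trajectories do not escape.

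\textit{Step 1: collars.} By (S2) there is a proper $\sigma$-smooth function $f:X\to[0,\infty)$. By Sard's theorem there are arbitrarily large numbers $c$ which are regular values of $f$ on every stratum. In a smooth chart centered at a point of $f^{-1}(c)$, some coordinate field of $\R^i$ has nonzero derivative on $f$ at that point. Normalizing and patching these fields gives an admissible field whose derivative on $f$ is $1$ near $f^{-1}(c)$. Its flow trivializes $f$ near $c$, by a homeomorphism which is a diffeomorphism on each stratum.

Compose $f$ with a diffeomorphism of $[0,\infty)$ to obtain a proper function $r$ which is trivialized in this way over $(10n-2,10n+2)$ for every $n\geq1$. Put $r_n=r-10n$. The band $\{|r_n|<2\}$ is then $N_n\times(-2,2)$ with $N_n$ compact. All fibers of $\Sigma$ agree with $\sigma$ over $Q$. Hence Proposition~\ref{engulf} applies to this band with the smoothing of any fiber. We regard $r$ as a continuous function on $E$.

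\textit{Step 2: engulfing with parameters.} Fix $n$ and $t$, and let $D$ be the part of $E$ over $\R^{k-1}\times\{t\}$ where $|r_n|<2$. By induction there is a trivialization $\theta:M\times\R^{k-1}\to D$ with $\theta_0=\id$. The compact set $\bigcup_{q\in J}\theta_q^{-1}\{0\leq r_n\leq1\}$ lies in $\{|r_n|<2-\eps\}$ for some $0<\eps<1$. Since $J$ is connected and contains $0$, it follows that for all $q\in J$
\[
\theta_q\{r_n\leq-2+\eps\}\subset\{r_n<0\},\qquad \theta_q\{r_n\geq2-\eps\}\subset\{r_n>1\}.
\]
Take a smooth isotopy of $M$ whose end maps $\{r_n\leq2-\eps\}$ into $\{r_n<-2+\eps\}$, and conjugate it by $\theta$. We get a smooth family $(g_s)$ of automorphisms of $D$ over $\R^{k-1}$, with support proper over $\R^{k-1}$ and $g_0=\id$. Over $J$, the map $g_1$ takes $\{r_n\leq1\}$ into $\{r_n<0\}$.

\textit{Step 3: a barrier in one band.} Choose an admissible lift $\eta$ of $\partial_t$ to $E$, and fix an even $n$. By compactness, we can subdivide $[-T,T]$ at points $t_j=-T+j\delta$ so finely that the following holds. Every $\eta$-trajectory starting over $J\times[-T,T]$ at a point with $|r_n|\leq4$ exists for time $\delta$, and $r$ changes by less than $1$ along it.

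From now on we work over $\operatorname{int}J\times[-T,T]$. Let $D_j$ and $(g^j_s)$ be given by Step 2 for $t=t_j$. Reparametrize $g^j_s$ by $s\in[0,\delta]$, making it stationary near both ends. The flow $\Phi$ of $\eta$ embeds $D_j\times[0,\delta]$ in $\{|r_n|<3\}$, and we call the image the $j$-th \textit{tube}. On $D_j\times(0,\delta)$ this is a smooth open embedding. Push forward the velocity field of $g^j_s$ along it, extend by zero, and sum over $j$. The result is an admissible field $\zeta_n$, tangent to the fibers and supported in the tubes. The trajectory of $\eta+\zeta_n$ through $x\in D_j$ is
\[
s\longmapsto\Phi_s(g^j_sx),\qquad 0\leq s\leq\delta .
\]
These trajectories fill the $j$-th tube. All other trajectories over $[t_j,t_{j+1}]$ are trajectories of $\eta$.

We claim that no forward trajectory of $\eta+\zeta_n$ runs inside $\{|r_n|\leq4\}$ from $r_n=-4$ to $r_n=4$. Such a trajectory starts outside the tubes, so it satisfies $r_n<-3$ until the next time $t_j$. Suppose that at some time $t_j$ it is at a point $x$ with $r_n(x)\leq1$. If $x\notin D_j$, then $r_n(x)\leq-2$, and the trajectory follows $\eta$ and satisfies $r_n<-1$ until time $t_{j+1}$. If $x\in D_j$, it stays in the tube, where $r_n<3$. At time $t_{j+1}$ it is then at $\Phi_\delta(g^j_\delta x)$, where $r_n<1$. By induction on $j$, it never reaches $r_n=4$.

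\textit{Step 4: conclusion.} For odd $n$, construct $\zeta_n$ in the same way with $t$ reversed, so that the claim holds for backward trajectories. The sum $\xi=\eta+\sum_n\zeta_n$ is locally finite, and equals $\eta+\zeta_n$ on $\{|r_n|\leq4\}$. A forward trajectory of $\xi$ cannot cross an even band outwards, and a backward trajectory cannot cross an odd band outwards. So $r$ is bounded on every trajectory. Since $r$ is proper on $X$, every trajectory exists over the whole interval $(-T,T)$.

The flow of $\xi$ now identifies the part of $E$ over $(-T,T)^k$ with the product of $(-T,T)$ and the part over $(-T,T)^{k-1}\times\{0\}$. The latter is trivial by induction.

We thus have trivializations $\psi^m$ over $(-m,m)^k$ for all $m\geq1$, with $\psi^m_0=\id$. Pull back the family of automorphisms $(\psi^{m+1})^{-1}\psi^m$ along a smooth map $(-m-1,m+1)^k\to(-m,m)^k$ which is the identity on $[-m+1,m-1]^k$. Composing $\psi^{m+1}$ with the result makes it agree with $\psi^m$ over $[-m+1,m-1]^k$. After doing this for each $m$ in turn, the $\psi^m$ stabilize on compact sets to the required $\psi$.
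\end{proof}

\section{Classification of smoothings}

In this section we prove that smoothings form a constructible sheaf, and we identify the corresponding functor on the exit path $\infty$-category.

\subsection{The sheaf of smoothings}

As in \cite{AFT}, we use the extended simplices $\Delta^k_e=\{t\in\R^{k+1}\mid\sum t_j=1\}\cong\R^k$.

\begin{definition}
For $Q$-smooth spaces $X$ and $X'$, let $\Emb^Q(X,X')$ be the simplicial set whose $k$-simplices are the $Q$-smooth open embeddings $X\times\Delta^k_e\to X'\times\Delta^k_e$ over $\Delta^k_e$. These form a simplicial category. We denote the associated $\infty$-category by $\Snglr^Q$, and its full subcategory of basics by $\Bsc^Q$. Thus $\Btop=\Bsc^{\emptyset}$ and $\Bsm=\Bsc^P$. The invertible simplices of $\Emb^Q(X,X)$ form a simplicial group $\Aut^Q(X)$. We write $\Homeo=\Aut^\emptyset$ and $\Diff=\Aut^P$.

The \textit{space of smoothings} $\Sm(X)$ is the simplicial set whose $k$-simplices are the families of smoothings of $X$ over $\Delta^k_e$.
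\end{definition}

Pullback makes $\Sm$ a simplicial functor, and hence a presheaf of spaces on $\Snglr^Q$. We identify a vertex $\sigma$ with its degeneracies, the constant families. In this subsection $X$ is $Q$-smooth and avoids dimension four.

\begin{lemma}\label{homogeneous}
For each smoothing $\sigma$, the map $h\mapsto h^\ast\sigma$ identifies $\Diff(X,\sigma)\backslash\Aut^Q(X)$ with a union of components of $\Sm(X)$. In particular, $\Sm(X)$ is a Kan complex. If two $k$-simplices $\Sigma$ and $\Sigma'$ agree on a horn, then $\Sigma'=h^\ast\Sigma$ for some $h\in\Aut^Q(X)_k$ which is the identity on that horn.
\end{lemma}

\begin{proof}
By Theorem~\ref{bundle}, every simplex lies in the $\Aut^Q(X)$-orbit of each of its vertices. The stabilizer of $\sigma$ is $\Diff(X,\sigma)$. This proves the first assertion. The second follows, since a quotient of a simplicial group by a subgroup is a Kan complex.

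For the last assertion, write $\Sigma=a^\ast\sigma$ and $\Sigma'=b^\ast\sigma$, with $\sigma$ a common vertex. On the horn, $ba^{-1}$ takes values in the simplicial group $\Diff(X,\sigma)$. Extend it to a $k$-simplex $c$ of this group, and put $h=a^{-1}c^{-1}b$.
\end{proof}

In particular, two smoothings lie in the same component exactly when they are \textit{isotopic}, that is, when one is the pullback of the other along an automorphism in the identity component of $\Aut^Q(X)$.

For compact $K\subset X$, put $\Sm(K)=\colim_{U\supset K}\Sm(U)$, the colimit being over open neighbourhoods.

\begin{proposition}\label{flexible}
For compact sets $K'\subset K$ in $X$, the restriction $\Sm(K)\to\Sm(K')$ is a Kan fibration.
\end{proposition}

\begin{proof}
A lifting problem is represented by a horn in $\Sm(U)$ and a filler $\Sigma'\in\Sm(V)_k$ of its restriction, for open sets $U\supset K$ and $K'\subset V\subset U$. Choose any filler $\Sigma\in\Sm(U)_k$. By Lemma~\ref{homogeneous}, we have $\Sigma'=h^\ast(\Sigma|_V)$ for some $h\in\Aut^Q(V)_k$ which is the identity on the horn.

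Let $C\subset V$ be a compact neighbourhood of $K'$. By Proposition~\ref{isotopyextension}, with a vertex of the horn as origin, there is $g\in\Aut^Q(U)_k$ which agrees with $h$ on $C$. On the horn, $g$ takes values in the simplicial subgroup of automorphisms fixing $C$ pointwise. Extend this horn to a $k$-simplex $g'$ of the subgroup. Then $g(g')^{-1}$ is the identity on the horn and agrees with $h$ on $C$. The pullback of $\Sigma$ along it solves the lifting problem.
\end{proof}

\begin{theorem}\label{sheaf}
The presheaf of spaces $U\mapsto\Sm(U)$ on $X$ is a sheaf.
\end{theorem}

\begin{proof}
In each simplicial degree, $U\mapsto\Sm(U)_k$ is a sheaf of sets. Since $X$ is locally compact and Hausdorff, we get isomorphisms of simplicial sets
\begin{gather*}
\Sm(K\cup L)\cong\Sm(K)\times_{\Sm(K\cap L)}\Sm(L),\\
\Sm(K)\cong\colim_{K\subset\operatorname{int}K'}\Sm(K'),\qquad \Sm(U)\cong\lim_{K\subset U}\Sm(K),
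\end{gather*}
for $K,K',L$ compact and $U$ open. By Proposition~\ref{flexible} the pullback is a homotopy pullback. The colimit is filtered. The limit may be computed along an exhaustion of $U$, where it is the limit of a tower of Kan fibrations. Also $\Sm(\emptyset)$ is a point. Hence $K\mapsto\Sm(K)$ is a $\mathcal K$-sheaf in the sense of \cite[Definition 7.3.4.1]{HTT}, and $U\mapsto\Sm(U)$ is its right Kan extension. The latter is a sheaf by \cite[Theorem 7.3.4.9]{HTT}.
\end{proof}

\subsection{The tangent classifier}

Here $X$ is any $Q$-smooth space.

\begin{lemma}\label{basics}
A $Q$-smooth open embedding $e:B\to B'$ of basics whose cores lie over the same element of $P$ is an equivalence in $\Bsc^Q$.
\end{lemma}

\begin{proof}
The image of $e$ is a neighbourhood of a point of the core of $B'=\R^i\times C(Z)$. Shrink $\R^i$ into a small ball around this point. At the same time shrink the cone, using embeddings of $[0,\infty)$ which are the identity near $0$. This joins the identity of $B'$ to an embedding of the form $ef$, with $f:B'\to B$. So $e$ has a right inverse $f$ up to homotopy. The same argument applies to $f$. Hence $f$, and therefore $e$, is an equivalence.
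\end{proof}

We recall the exodromy equivalence \cite[Theorem A.9.3]{HA}. It identifies the constructible sheaves of spaces on $X$ with $\Fun(\Exit_P(X),\spaces)$. Stalks correspond to values, and global sections correspond to the limit.

\begin{proposition}\label{classifier}
There is a functor $\tau_X:\Exit_P(X)\op\to\Bsc^Q$, sending $x$ to a chart $B_x$ centered at $x$, with the following property. Let $F$ be a presheaf on $\Snglr^Q$ whose restriction to the open subsets of $X$ is a sheaf. Then this sheaf is constructible, and corresponds to $F\circ\tau_X\op$, naturally in $F$. In particular,
\[
F(X)\simeq\lim_{\Exit_P(X)}F\circ\tau_X\op .
\]
\end{proposition}

\begin{proof}
Let $\mathscr B(X)$ be the poset of open subsets of $X$ which are isomorphic to $Q$-smooth basics. It is a basis of the topology, and it maps to $\Bsc^Q$. Let $L:\PSh(\mathscr B(X))\to\Shv(X)$ be the left adjoint of restriction. The stalk of $LG$ at $x$ is the filtered colimit of the $G(U)$ with $x\in U\in\mathscr B(X)$. Indeed, both expressions preserve colimits in $G$, and they agree on representables. Since $X$ and its strata are paracompact of finite covering dimension, equivalences of sheaves on them are detected on stalks \cite[Sections 7.2.1 and 7.2.3]{HTT}.

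For a presheaf $G$ on $\Bsc^Q$, put $G_X=L(G|_{\mathscr B(X)})$. Let $B$ be a chart with core over $p$, and let $x$ be any point of its core. The charts $U\subset B$ containing $x$ have core over $p$. By Lemma~\ref{basics}, the map from $G(B)$ to the stalk of $G_X$ at $x$ is therefore an equivalence. Hence $G_X$ is constant on $B\cap X_p$, and so $G_X$ is constructible.

By exodromy, $G\mapsto G_X$ defines a functor
\[
\Exit_P(X)\longrightarrow\Fun(\PSh(\Bsc^Q),\spaces)
\]
which sends $x$ to evaluation at $B_x$. By the Yoneda lemma, the evaluation functors span a full subcategory equivalent to $(\Bsc^Q)\op$. This defines $\tau_X$, and by construction $G_X$ corresponds to $G\circ\tau_X\op$.

Finally, let $F$ be as in the statement, and let $G$ be its restriction to basics. The counit $G_X\to F|_X$ is an equivalence on stalks, and hence an equivalence.
\end{proof}

\subsection{The lifting theorem}

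\begin{proposition}\label{fibration}
Over the full subcategory of basics which avoid dimension four, the forgetful functor $\Bsm\to\Bsc^Q$ is equivalent to the right fibration classified by $\Sm$.
\end{proposition}

\begin{proof}
Throughout the proof we only consider spaces which avoid dimension four. Let $\mathscr E\to\Snglr^Q$ be the right fibration classified by $\Sm$. The smoothing of a smooth space $M$ is a vertex $\sigma_M$ of $\Sm(M)$, and smooth embeddings preserve these vertices. So the forgetful functor lifts to an essentially surjective functor $\Snglr^P\to\mathscr E$. On mapping spaces, this functor is the map from the strict fiber to the homotopy fiber over $\sigma_M$ of
\[
\Emb^Q(M,M')\longrightarrow\Sm(M),\qquad e\longmapsto e^\ast\sigma_{M'} .
\]
Put $G=\Aut^Q(M)$ and $H=\Diff(M)$. By Lemma~\ref{homogeneous}, $H\backslash G$ is a union of components of $\Sm(M)$. Over it, the displayed map is the projection $\Emb^P(M,M')\times_HG\to H\backslash G$. Since $H$ acts freely on $G$, the strict fiber is the homotopy fiber. Hence $\Snglr^P\simeq\mathscr E$.

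It remains to see that a smoothing $M$ of a $Q$-smooth basic is equivalent in $\Snglr^P$ to a smooth basic. Choose a smooth chart $B\subset M$ centered at a point of the core. The inclusion is an equivalence in $\Snglr^Q$ by Lemma~\ref{basics}. Right fibrations are conservative, so it is an equivalence in $\Snglr^P$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a $Q$-smooth space which avoids dimension four. Then $U\mapsto\Sm(U)$ is a constructible sheaf on $X$, and $\Sm(X)$ is equivalent to the space of lifts of $\tau_X:\Exit_P(X)\op\to\Bsc^Q$ along $\Bsm\to\Bsc^Q$. Its components are the isotopy classes of smoothings.
\end{theorem}

\begin{proof}
By Theorem~\ref{sheaf} and Proposition~\ref{classifier}, the sheaf is constructible and $\Sm(X)\simeq\lim\Sm\circ\tau_X\op$. This limit is the space of sections of the right fibration over $\Exit_P(X)\op$ classified by $\Sm\circ\tau_X\op$ \cite[Corollary 3.3.3.4]{HTT}. The values of $\tau_X$ avoid dimension four. So by Proposition~\ref{fibration}, this fibration is the pullback of $\Bsm\to\Bsc^Q$ along $\tau_X$. The last assertion follows from Lemma~\ref{homogeneous}.
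\end{proof}

This is Theorem~\ref{introB}, and the case $Q=\emptyset$ is Theorem~\ref{introA}.

\section{Applications}

We now describe the lifting problem in more concrete terms, and return to the finiteness questions of \cite{Volpe}.

\subsection{Obstruction theory along a stratum}

\begin{theorem}\label{obstruction}
Let $X$ be a $Q$-smooth space which avoids dimension four. Let $X_p$ be a closed stratum, and $\sigma$ a smoothing of $X\setminus X_p$. There is a fibration over $X_p$ whose fiber at $x$ is the homotopy fiber $F_x$ of
\[
\Sm(B_x)\longrightarrow\Sm(B_x\setminus X_p)
\]
over $\sigma$, and whose space of sections is the homotopy fiber of $\Sm(X)\to\Sm(X\setminus X_p)$ over $\sigma$. In particular, $\sigma$ is isotopic to a smoothing which extends to $X$ if and only if this fibration has a section.
\end{theorem}

\begin{proof}
Let $\iota$ be the inclusion of $X_p$, and consider the sheaf $\mathscr G(U)=\Sm(U\setminus X_p)$ on $X$. It is the direct image of the restriction of $\Sm$ to $X\setminus X_p$. The square
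\[
\begin{tikzcd}
\Sm\arrow[r]\arrow[d] & \iota_\ast\iota^\ast\Sm\arrow[d]\\
\mathscr G\arrow[r] & \iota_\ast\iota^\ast\mathscr G
\end{tikzcd}
\]
is a pullback, as one sees by restricting to $X_p$ and to its complement. Removing the stratum over $p$ is a simplicial functor, so Proposition~\ref{classifier} applies to $\mathscr G$. Thus $\iota^\ast\Sm$ and $\iota^\ast\mathscr G$ are locally constant, with stalks $\Sm(B_x)$ and $\Sm(B_x\setminus X_p)$. The fiber of $\iota^\ast\Sm\to\iota^\ast\mathscr G$ over the section $\sigma$ is then a locally constant sheaf on the manifold $X_p$, or equivalently a fibration over it. Taking global sections in the square gives the result.
\end{proof}

Ordinary obstruction theory now applies. Beginning with the open strata, one meets successive obstructions in $H^{j+1}(X_p;\pi_jF_x)$ for $j<\dim X_p$, with the usual interpretation for $j\leq1$. For example, suppose that $X_p$ is contractible. If $\sigma$ extends up to isotopy over one chart centered on $X_p$, then it extends up to isotopy over all of $X$.

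\subsection{Automorphisms of basics}

In the rest of the paper $Q=\emptyset$. A subscript $c$ denotes simplices which are supported in a compact set independent of the parameter.

\begin{theorem}\label{morlet}
Let $B=\R^i\times C(Z)$ be a smooth basic with no stratum of dimension four. Let $F$ be the homotopy fiber of $\Sm(B)\to\Sm(B\setminus\R^i)$, based at the given smoothing $\sigma$. Then the classifying space of $\Diff_c(B)$ is equivalent to the base point component of $\Omega^iF$.
\end{theorem}

\begin{proof}
We compute the homotopy fiber $W$ of $\Sm(B)\to\Sm(B\setminus\{0\})$ over $\sigma$ in two ways. The spaces $B$ and $B\setminus\{0\}$ have the same complement of the core. Apply Theorem~\ref{obstruction} to both. The fibration over $\R^i$ is trivial, so $W$ is the homotopy fiber of $F\to\operatorname{Map}(\R^i\setminus\{0\},F)$. That is, $W\simeq\Omega^iF$.

Next, put $|(v,[s,z])|=\max(|v|,s)$. Let $K=\{|x|\leq1\}$ and $K'=\{|x|=1\}$. The inclusions $\{|x|<1+\eps\}\subset B$ and $\{1-\eps<|x|<1+\eps\}\subset B\setminus\{0\}$ are isotopy equivalences. Hence $W$ is the homotopy fiber of $\Sm(K)\to\Sm(K')$, which by Proposition~\ref{flexible} is the strict fiber. The interior of $K$ is smoothly isomorphic to $B$. So $W$ is equivalent to the simplicial set $\Sm_c(B)$ of families which agree with $\sigma$ outside a compact set.

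For such a family, lift the coordinate fields of the parameter space to admissible fields which are the standard ones outside a compact subset of $B$. Their flows give a compactly supported trivialization. As in Lemma~\ref{homogeneous}, it follows that $\Diff_c(B)\backslash\Homeo_c(B)$ is a union of components of $\Sm_c(B)$. Finally, $\Homeo_c(B)$ is contractible by the Alexander trick: conjugate by the scaling $(v,[s,z])\mapsto(\lambda v,[\lambda s,z])$ and let $\lambda$ tend to $0$. So this quotient is connected, and it is a classifying space for $\Diff_c(B)$.
\end{proof}

For $Z=\emptyset$ we have $F\simeq\mathrm{Top}(i)/O(i)$, and this is Morlet's theorem.

\subsection{The case of compact $C^0$-stratifications}

\begin{corollary}\label{whitney}
Let $X\to P$ be a compact stratified space with no stratum of dimension four.
\begin{enumerate}[(i)]
\item $X$ is stratified homeomorphic to a Whitney stratified subset of a Euclidean space if and only if $\tau_X$ lifts to Thom--Mather basics. In this case $X$ is triangulable.
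\item If $\tau_X$ lifts to smooth basics of either kind, then $\Exit_P(X)$ is a finite $\infty$-category.
\end{enumerate}
\end{corollary}

\begin{proof}
A Whitney stratified set has a Thom--Mather structure \cite{Mather}. Conversely, a compact Thom--Mather space can be realized as a Whitney stratified set \cite{Teufel}, and is triangulable \cite{Goresky}. So (i) follows from Theorem~\ref{main}. Whitney stratified sets are conically smooth \cite{NV}. Hence in (ii) the space $X$ has a conically smooth structure in both cases, and $\Exit_P(X)$ is finite by \cite[Theorem 3.10]{Volpe}.
\end{proof}

Thus, away from dimension four, the finiteness obstruction of \cite{Volpe} is an obstruction to lifting the tangent classifier, and lifting is the complete condition.

We close with the stable problem, where no condition on dimensions is needed. For a stratified space $V$, put $\Sm^{\mathrm{st}}(V)=\colim_k\Sm(V\times\R^k)$.

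\begin{corollary}
For every compact stratified space $X\to P$, there is an equivalence
\[
\Sm^{\mathrm{st}}(X)\simeq\lim_{\Exit_P(X)}\Sm^{\mathrm{st}}\circ\tau_X\op .
\]
In particular, $X\times\R^k$ admits a smoothing for some $k$ if and only if this limit is nonempty.
\end{corollary}

\begin{proof}
For $k\geq5$, the space $X\times\R^k$ avoids dimension four. By Theorem~\ref{sheaf}, $U\mapsto\Sm(U\times\R^k)$ is then a sheaf on $X$. Proposition~\ref{classifier} expresses $\Sm(X\times\R^k)$ as a limit over $\Exit_P(X)$, compatibly in $k$. This $\infty$-category is compact, so limits over it commute with filtered colimits \cite[Remark 3.7 and Theorem 3.10]{Volpe}.
\end{proof}

\begin{thebibliography}{HTWW00}

\bibitem[AH76]{AH76} D.~R. Anderson and W.-C. Hsiang. Extending combinatorial PL structures on stratified spaces. \textit{Invent. Math.} 32 (1976), 179--204.

\bibitem[AH77]{AH77} D.~R. Anderson and W.-C. Hsiang. The functors $K_{-i}$ and pseudo-isotopies of polyhedra. \textit{Ann. of Math.} 105 (1977), 201--223.

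\bibitem[AH80]{AH80} D.~R. Anderson and W.-C. Hsiang. Extending combinatorial piecewise linear structures on stratified spaces. II. \textit{Trans. Amer. Math. Soc.} 260 (1980), 223--253.

\bibitem[AFT17]{AFT} D.~Ayala, J.~Francis and H.~L. Tanaka. Local structures on stratified spaces. \textit{Adv. Math.} 307 (2017), 903--1028.

\bibitem[BL74]{BL} D.~Burghelea and R.~Lashof. The homotopy type of the space of diffeomorphisms. I. \textit{Trans. Amer. Math. Soc.} 196 (1974), 1--36.

\bibitem[Don83]{Donaldson} S.~K. Donaldson. An application of gauge theory to four-dimensional topology. \textit{J. Differential Geom.} 18 (1983), 279--315.

\bibitem[EK71]{EK} R.~D. Edwards and R.~C. Kirby. Deformations of spaces of imbeddings. \textit{Ann. of Math.} 93 (1971), 63--88.

\bibitem[FQ90]{FQ} M.~H. Freedman and F.~Quinn. \textit{Topology of 4-manifolds}. Princeton University Press, 1990.

\bibitem[Gor78]{Goresky} R.~M. Goresky. Triangulation of stratified objects. \textit{Proc. Amer. Math. Soc.} 72 (1978), 193--200.

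\bibitem[Gro86]{Gromov} M.~Gromov. \textit{Partial differential relations}. Springer, 1986.

\bibitem[HTWW00]{HTWW} B.~Hughes, L.~R. Taylor, S.~Weinberger and B.~Williams. Neighborhoods in stratified spaces with two strata. \textit{Topology} 39 (2000), 873--919.

\bibitem[KS77]{KS} R.~C. Kirby and L.~C. Siebenmann. \textit{Foundational essays on topological manifolds, smoothings, and triangulations}. Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem[LR78]{LR} R.~Lashof and M.~Rothenberg. $G$-smoothing theory. \textit{Proc. Sympos. Pure Math.} 32, Part 1 (1978), 211--266.

\bibitem[Lur09]{HTT} J.~Lurie. \textit{Higher topos theory}. Ann. of Math. Studies 170, Princeton University Press, 2009.

\bibitem[Lur17]{HA} J.~Lurie. \textit{Higher algebra}. 2017.

\bibitem[Mat12]{Mather} J.~Mather. Notes on topological stability. \textit{Bull. Amer. Math. Soc.} 49 (2012), 475--506.

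\bibitem[M\"ul14]{Mueller} S.~M\"uller. Uniform approximation of homeomorphisms by diffeomorphisms. \textit{Topology Appl.} 178 (2014), 315--319. arXiv:0901.1002.

\bibitem[Mun60]{Munkres} J.~Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. \textit{Ann. of Math.} 72 (1960), 521--554.

\bibitem[NV23]{NV} G.~Nocera and M.~Volpe. Whitney stratifications are conically smooth. \textit{Selecta Math.} 29 (2023).

\bibitem[Qui82]{Quinn82} F.~Quinn. Ends of maps. II. \textit{Invent. Math.} 68 (1982), 353--424.

\bibitem[Qui88]{Quinn88} F.~Quinn. Homotopically stratified sets. \textit{J. Amer. Math. Soc.} 1 (1988), 441--499.

\bibitem[Sie72]{Siebenmann} L.~C. Siebenmann. Deformation of homeomorphisms on stratified sets. \textit{Comment. Math. Helv.} 47 (1972), 123--163.

\bibitem[Teu81]{Teufel} M.~Teufel. Abstract prestratified sets are (b)-regular. \textit{J. Differential Geom.} 16 (1981), 529--536.

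\bibitem[Ver84]{Verona} A.~Verona. \textit{Stratified mappings: structure and triangulability}. Lecture Notes in Math. 1102, Springer, 1984.

\bibitem[Vol24]{Volpe} M.~Volpe. Finiteness and finite domination in stratified homotopy theory. arXiv:2412.04745, 2024.

\end{thebibliography}

\end{document}
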